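\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\St}{{\rm St}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\x}{{\bf x}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}

\title{Special cycles on $p$-adically uniformized varieties and derivatives of $p$-adic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\footnote[0]{2020 \textit{Mathematics Subject Classification}. Primary 14G22; Secondary 11F67, 14C25}
\footnote[0]{\textit{Key words and phrases}. Drinfel'd's symmetric space, $p$-adic Abel--Jacobi map, $p$-adic Gross--Zagier formula, Griffiths group}

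\begin{abstract}
Let $X_\Gamma$ be a compact quotient of Drinfel'd's symmetric space of odd dimension $2m-1$ over a $p$-adic field $K$. A quadratic extension $L/K$ gives rise to homologically trivial special cycles $Z$ of codimension $m$ on $X_\Gamma$. (I) We show that the toric component of the $p$-adic Abel--Jacobi class of $Z$ is the first derivative of an anticyclotomic $p$-adic measure, which interpolates the ${\rm SL}_m(L)$-periods of automorphic forms of Steinberg type. This extends the $p$-adic Gross--Zagier formula of Bertolini and Darmon from curves to all odd dimensions. (II) We prove a non-vanishing theorem for these derivatives. It follows that for $m\ge2$ and every $\Gamma$, the Griffiths groups of the finite \'etale coverings of $X_\Gamma$ have unbounded rank.
\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $K$ be a $p$-adic field and $V$ a $K$-vector space of dimension $n=2m$. We regard the vectors of $V$ as linear forms on a projective space of dimension $d=2m-1$. Drinfel'd's symmetric space $X$ is the locus where no non-zero vector vanishes. For a discrete, cocompact and torsionfree subgroup $\Gamma$ of $G={\rm SL}(V)$, the quotient $X_\Gamma=\Gamma\backslash X$ is a smooth projective variety. For suitable $\Gamma$ it is a component of a unitary Shimura variety, and over ${\mathbb C}$ a compact ball quotient \cite{rz}. Its cohomology is studied in \cite{ss}, \cite{desh}, \cite{ito}, \cite{gk}. One motivation given by Grosse-Kl\"onne \cite{gk} is the arithmetic of the case $d=1$, where this cohomology links algebraic cycles to derivatives of $p$-adic $L$-functions. Here we establish such a link for every odd $d$.

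{\bf (a)} Let $L/K$ be a quadratic extension, $e$ its ramification index, and $L^1$ its group of elements of norm one. Give $V$ a structure of $L$-vector space such that, with $H={\rm SL}_L(V)$, the group $\Gamma_H=\Gamma\cap H$ is cocompact in $H$. For $m\ge2$ such a structure exists for all $\Gamma$ and $L$ (Proposition \ref{exist}). We compare two objects.

(i) The space $X_L$ contains two conjugate copies $Y^+,Y^-$ of Drinfel'd's space of dimension $m-1$ over $L$. Their quotients by $\Gamma_H$ define cycles $Z^+,Z^-$ on $X_{\Gamma,L}$. The difference $Z=Z^+-Z^-$ is homologically trivial, and has an Abel--Jacobi class
$$AJ(Z)\in H^1\bigl(L,H^{2m-1}_{\rm et}(X_{\Gamma,\overline K},\Q_p(m))\bigr).$$

(ii) Let $\St$ be the Steinberg representation of $G$. An element $\mu\in\Hom_\Gamma(\St,\Z_p)$ is a $\Gamma$-invariant harmonic cochain, or equivalently an automorphic form of Steinberg type. Its periods over $\Gamma_H\backslash H$ are recorded by a $\Z_p$-valued measure $\cL_\mu$ on $L^1$, which has total mass zero. The derivative of $\cL_\mu$ at the trivial character is the multiplicative integral $\cL'_\mu$ of the identity function of $L^1$. It lies in the $p$-adic completion $\widehat{L^1}$.

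{\bf (b)} For $m=1$ the cycles $Z^\pm$ are points on a Mumford curve. In the arithmetic case they are Heegner points, and $\cL_\mu$ is a partial anticyclotomic $p$-adic $L$-function. Bertolini and Darmon \cite{bd} proved that $\cL'_\mu$ is the image of $Z$ in the $p$-adically uniformized Jacobian. Iovita and Spiess \cite{iosp} and Masdeu \cite{mas} treated higher weights, still over a curve. In higher dimension, Raskind and Xarles \cite{rx} attached $p$-adic tori to varieties with totally degenerate reduction; these receive a component of the Abel--Jacobi map. Besser and Raskind \cite{br} ask how such toric regulators are related to $L$-functions. We know of no earlier formula of this kind on $X_\Gamma$ for $d>1$. The higher dimensional formulas of Li and Liu \cite{ll} and of Disegni and Zhang \cite{dz} concern heights of other cycles.

For $m\ge2$ the periods in (ii) are twisted unitary Friedberg--Jacquet periods. Their relation to central $L$-values is the subject of the conjectures and theorems of Leslie, Xiao and Zhang \cite{lxz}. A reciprocity law for such periods, of a different kind, is proved in \cite{cz}.

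{\bf (c)} Our first result is Theorem \ref{main}. The class $AJ(Z)$ has a well defined toric component $aj(Z)$. This is a linear map, with values in $\widehat{L^1}\otimes\Q$, on a graded piece of the covering filtration. That graded piece is parametrized by the harmonic cochains through an isomorphism $\mu\mapsto\xi_\mu$. We prove
\begin{gather}aj(Z)(\xi_\mu)=\pm\, e^{1-m}\cdot\cL'_\mu\qquad\mbox{for all }\mu.\label{einl}\end{gather}

For curves one computes with theta functions. We replace them by symbols $\{x_1/x_0,\ldots,x_m/x_0\}$, which describe the \'etale cohomology of $X$ by a theorem of Colmez, Dospinescu and Nizio\l{} \cite{cdn}. On $Y^+$ the $m+1$ forms $x_i$ satisfy a linear relation with coefficients in $L$. Hence the symbol becomes a sum of shorter symbols, multiplied by the Kummer classes of these coefficients. On $Y^-$ the conjugate coefficients appear. Their quotients lie in $L^1$, and summing over $\Gamma_H\backslash H$ produces $\cL'_\mu$.

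{\bf (d)} The right hand side of (\ref{einl}) can be computed when $\mu$ is the Poincar\'e series of a periodic apartment. After passing to a deep enough subgroup of $\Gamma$, it is $p$-adically close to a power of an explicit product of determinants. This gives our second result, Theorem \ref{griff}.

\medskip
{\it For every $m\ge2$ and every $\Gamma$, the Griffiths groups in codimension $m$ of the varieties $X_{\Gamma'}$, for $\Gamma'\subset\Gamma$ of finite index, have unbounded rank.}
\medskip

In fact the cycles are independent modulo all images, under correspondences, of homologically trivial cycles of codimension less than $m$. This last step uses the monodromy weight theorem for $X_\Gamma$.

The results have the following limits. We prove that $\cL_\mu$ interpolates periods, but we neither prove nor use a formula relating these to complex $L$-values. We do not decide the non-vanishing of $\cL'_\mu$ for a prescribed eigenform. Coefficients are constant throughout, and we do not address Schneider's splitting conjecture discussed in \cite{gk}.

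{\bf (e)} Section \ref{symb} collects facts on special representations and symbols. In section \ref{meas} we construct $\cL_\mu$, in section \ref{abel} we prove (\ref{einl}), and in section \ref{nonv} we prove the non-vanishing. The appendix section \ref{peri} shows that $\cL_\mu$ detects all periods of $\mu$. The appendix section \ref{exis} constructs the $L$-structures.\\

{\it Notations:} $C$ is a completed algebraic closure of $K$ containing $L$, and $G_L$ is the absolute Galois group of $L$. We write $a\mapsto\overline a$ for the conjugation of $L/K$ and fix $\alpha\in L^\times$ with $\overline\alpha=-\alpha$. We put $\widetilde H={\rm GL}_L(V)$ and $A_\Q=A\otimes\Q$. Cohomology of spaces is \'etale cohomology, and $\{u\}$ is the Kummer class of a unit $u$. If $\x$ is a tuple, $\x^i$ is obtained by omitting $x_i$. A sign $\pm$ never depends on the variable arguments of a formula.

\section{Special representations and symbols}
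\label{symb}

Let $P(V)$ be the profinite set of lines in $V$. For a function $F$ on $P(V)^{j+1}$ put $\partial F(\x)=\sum_i(-1)^iF(\x^i)$. Let $S_j$ be the group of locally constant functions $F:P(V)^{j+1}\to\Z$ which vanish on linearly dependent tuples and satisfy $\partial F=0$. Put $S_j^*=\Hom(S_j,\Z_p)$. Then $S_0=\Z$, and $S_{n-1}$ is the Steinberg module $\St=\St(V)$.

In the same way we have $\St(W)$ for any $K$-vector space $W$, and the Steinberg module $\St_L$ of the $L$-vector space $V$. Let $I_j$ be the module of locally constant sections of $W\mapsto\St(W)$ on the Grassmannian of $j$-dimensional subspaces of $V$. We view its elements as functions of $j$ vectors.

We use the following known facts.

(F1) Take a function on flags $W_1\subset\ldots\subset W_j$ with $\dim W_i=i$, and form its alternating sum over the flags spanned by $x_0,\ldots,x_j$. This identifies $S_j$ with the generalized Steinberg module ${\rm Sp}_j$. Every element of $S_j^*$ is given by a measure on $P(V)^{j+1}$. For $1\le j\le n-1$ there is an exact sequence
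$$0\longrightarrow S_{j-1}\longrightarrow I_j\stackrel{\partial}{\longrightarrow}S_j\longrightarrow0.$$
See \cite{ss}, \cite{iovspi}, \cite{cdn}. The ${\rm GL}(V)$-representation $S_j/p$ is irreducible \cite{gksp}.

(F2) Among smooth representations of $G$ over $\Q$, the group $\Ext^i(S_{j,\Q},S_{k,\Q})$ has dimension one if $i=|j-k|$ and vanishes otherwise \cite{orlik}, \cite{dat}.

(F3) The groups $H_i(\Gamma,S_j)$ are finitely generated. The group $H^{2i}(X_{\Gamma,C},\Q_p)$ has dimension one for $0\le i\le d$. The $d+1$ graded pieces of the covering filtration of $H^d(X_{\Gamma,C},\Q_p)$ have equal dimension. See \cite{ss}, and recall that $d$ is odd.

(F4) For $\Lambda=\Z_p$ or $\Z/p^r$ we have $H^j(X_C,\Lambda(j))=\Hom(S_j,\Lambda)$, equivariantly and with trivial Galois action. These groups vanish for $j>d$. The isomorphism is given by integration of the symbols
$$\{\x\}=\{x_1/x_0\}\cup\ldots\cup\{x_j/x_0\}.$$
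That is, modulo $p^r$ the class of a measure $\rho$ restricts on an affinoid to $\int\{\x\}\,d\rho(\x)$, the integrand being locally constant. This is \cite{cdn} Theorem 1.1. The same holds with $p$ replaced by any other prime \cite{ss}, \cite{iovspi}.

Let $\cB_W$ be the Bruhat--Tits building of ${\rm SL}(W)$. An ordered basis $\x$ of $W$ defines an oriented apartment. For an oriented chamber $c$, let $\delta_c(\x)\in\{0,\pm1\}$ be the coefficient of $c$ in this apartment. Then $\delta_c\in\St(W)$, by \cite{bs}.

\begin{lem}\label{res} Let $\Lambda=\Z/p^r$ and $f\in S_j\otimes\Lambda$. For every sufficiently large affinoid $U\subset X$ there is a Galois invariant linear form ${\rm res}_f$ on $H^j(U_C,\Lambda(j))$ such that ${\rm res}_f\{\x\}=f(\x)$ for all $\x$. In particular ${\rm res}_f(\xi|_U)=\xi(f)$ for $\xi\in H^j(X_C,\Lambda(j))$.
\end{lem}

{\sc Proof:} The elements $f$ with this property form a ${\rm GL}(V)$-submodule. By the irreducibility in (F1), it suffices to find one which is non-zero modulo $p$.

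Choose a basis $b_0,\ldots,b_d$ of $V$. Let ${\mathcal H}$ be the completed residue field of the corresponding Gauss point of $X_C$. The residue field of ${\mathcal H}$ is the rational function field in the $b_i/b_0$. Compose the valuation of ${\mathcal H}$ with the lexicographic order of vanishing in $b_1/b_0,\ldots,b_j/b_0$. Modulo the values of constants we obtain a Galois invariant homomorphism $w:{\mathcal H}^\times\to\Z^j$.

The map $(u_1,\ldots,u_j)\mapsto\det(w(u_1),\ldots,w(u_j))$ satisfies the Steinberg relation. By the norm residue isomorphism \cite{voe} it defines a linear form on $H^j({\mathcal H},\Lambda(j))$. The value of this form on $\{\x\}$ is $f(\x)=\det(w(x_i/x_0))$. This function is locally constant and satisfies $\partial f=0$. It vanishes on dependent tuples, because two terms of a linear relation must have the same valuation. Finally $f(b_0,\ldots,b_j)=1$.\hfill$\Box$

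\section{The measure $\cL_\mu$}
\label{meas}

Fix a non-zero alternating $L$-multilinear form $\Delta:V^m\to L$. Let $O$ be the open set of $m$-dimensional $K$-subspaces $W\subset V$ with $LW=V$. If $\x$ is a basis of $W\in O$, then
$$\nu(W)=\nu(\x)=\Delta(\x)/\overline{\Delta(\x)}\in L^1$$
depends only on $W$. For $h\in\widetilde H$ we have $\nu(hW)=\nu(h)\nu(W)$, where $\nu(h)=\det h/\overline{\det h}$. The fibres of $\nu:O\to L^1$ are the $H$-orbits.

For $W\in O$ we have $V=W\oplus\alpha W$, and we use $\alpha$ to identify $W$ with $V/W$. The building $\cB_W$ is a union of apartments of the building $\cB_L$ of $H$. Each chamber of $\cB_W$ is divided into $e^{m-1}$ chambers of $\cB_L$.

Viewing $f\in\St_L$ as a function of $K$-lines gives an inclusion $\St_L\subset S_{m-1}\subset I_m$. The section $W\mapsto f|_W$ has compact support in $O$. For a locally constant function $\varphi$ on $L^1$, we may therefore multiply it by $\varphi\circ\nu$. Call the product $\varphi f$, and define
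\begin{gather}\Theta_\varphi:\St_L\longrightarrow S_m,\qquad
\Theta_\varphi f(\x)=\partial(\varphi f)(\x)=\sum_{i=0}^m(-1)^i\varphi(\nu(\x^i))\,f(\x^i).\label{theta}\end{gather}
A term is zero if $\x^i$ is not an $L$-basis. The map $\Theta_\varphi$ is $H$-equivariant, and $\Theta_1=0$.

Let ${\mathcal I}$ be the module of locally constant sections of $W\mapsto\St(W)\otimes\St(V/W)$ on the Grassmannian of $m$-dimensional subspaces. By (F1), the projection from functions on full flags onto $\St$ factors through a surjection ${\rm sh}:{\mathcal I}\to\St$. On a basis $\x$ of $V$ it is given by
$${\rm sh}(s)(\x)=\sum_{|I|=m}\epsilon_I\,s(W_I)(\x_I,\x_{I^c}).$$
Here $W_I$ is the span of the subtuple $\x_I$, and $\epsilon_I$ is the sign of the shuffle.

For a chamber $c$ of $\cB_L$, define $s_c\in{\mathcal I}$, with compact support in $O$, by $s_c(W)=\delta_c|_W\otimes\delta_c|_W$. It does not depend on an orientation of $c$. Put $v_{c,\varphi}={\rm sh}(\varphi s_c)\in\St$.\\

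{\bf Definition} For $\mu\in\Hom_\Gamma(\St,\Z_p)$, let $\cL_\mu$ be the $\Z_p$-valued measure on $L^1$ given by
$$\cL_\mu(\varphi)=\sum_{c\ {\rm mod}\ \Gamma_H}\mu(v_{c,\varphi}).$$
Put $\cL'_\mu=\lim\prod_Ut_U^{\cL_\mu(U)}\in\widehat{L^1}$. The limit is over the partitions of $L^1$ into compact open sets $U$, with $t_U\in U$.\\

Thus $\lambda(\cL'_\mu)=\cL_\mu(\lambda)$ for every continuous homomorphism $\lambda:L^1\to\Z_p$. The group $H$ is transitive on the chambers of $\cB_L$. Fix one chamber $c_0$, give its stabilizer volume one, and write $v_\varphi=v_{c_0,\varphi}$. Then
\begin{gather}\cL_\mu(\varphi)={\mathcal P}_\mu(v_\varphi),\qquad\mbox{where}\quad{\mathcal P}_\mu(v)=\int_{\Gamma_H\backslash H}\mu(hv)\,dh.\label{period}\end{gather}

We now relate $\cL_\mu$ to $\Theta_\varphi$. Since buildings are contractible, the locally constant sections of $W\mapsto\St(W)\otimes C_\bullet(\cB_{V/W})$ form a resolution of $I_m$. Here $C_\bullet$ denotes oriented chains. In the top degree apply $c\mapsto\delta_c$ and then ${\rm sh}$. This defines a class in $\Ext^{m-1}(I_{m,\Q},\St_\Q)$.

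By (F2), the groups $\Ext^i(S_{m-1,\Q},\St_\Q)$ vanish for $i<m$. So this class is the pullback under $\partial$ of a unique class
$${\mathfrak n}\in\Ext^{m-1}(S_{m,\Q},\St_\Q).$$
It induces ${\mathfrak n}_*:H_{m-1}(\Gamma,S_m)_\Q\to H_0(\Gamma,\St)_\Q$, and likewise for $\Gamma_H$. Using (F3), we put
$$\cG=H^{m-1}(\Gamma,S_m^*)_\Q=\Hom(H_{m-1}(\Gamma,S_m),\Q_p),\qquad\xi_\mu=\mu\circ{\mathfrak n}_*\in\cG.$$

The group $\Gamma_H$ acts freely on the simplices of $\cB_L$, so $C_\bullet(\cB_L)$ computes its homology. Oriented apartments are cycles. Hence the following chain is a cycle:
$$z=\sum_{c\ {\rm mod}\ \Gamma_H}\delta_c\otimes c\ \in\ H_{m-1}(\Gamma_H,\St_L).$$

\begin{pro}\label{comp} In $H_0(\Gamma_H,\St)_\Q$ we have
$${\mathfrak n}_*\Theta_\varphi z=\pm e^{1-m}\sum_{c\ {\rm mod}\ \Gamma_H}v_{c,\varphi}.$$
Consequently $\xi_\mu(\Theta_\varphi z)=\pm e^{1-m}\cL_\mu(\varphi)$.
\end{pro}

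{\sc Proof:} Let $I_O\subset I_m$ consist of the sections with compact support in $O$. The class $\Theta_\varphi z$ is the image under $\partial$ of the class of $\sum_c\varphi\delta_c\otimes c$ in $H_{m-1}(\Gamma_H,I_O)$.

Give $\cB_W$ the simplicial structure induced by $\cB_L$. The sections of $W\mapsto\St(W)\otimes C_\bullet(\cB_W)$ with compact support in $O$ form a subcomplex of $I_O\otimes C_\bullet(\cB_L)$. Both complexes resolve $I_O$. Both are direct sums indexed by the simplices of $\cB_L$, so their terms are induced $\Gamma_H$-modules, and the inclusion stays injective on coinvariants.

If $c$ does not lie in $\cB_W$, then $\delta_c|_W=0$. Therefore our cycle lies in the subcomplex. The map $c\mapsto\delta_c|_W$ sends it to $\sum_c\varphi s_c$. Composed with the subdivision of chains, this map is $e^{m-1}$ times the one used to define ${\mathfrak n}$. Now apply ${\rm sh}$.\hfill$\Box$\\

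Taking $\varphi=1$ gives:

\begin{kor}\label{zero} We have $\cL_\mu(1)=0$. Every $H$-invariant linear form on $\St_\Q$ vanishes at $v_1$.
\end{kor}

\begin{lem}\label{iso} The map $\mu\mapsto\xi_\mu$ is an isomorphism $\Hom_\Gamma(\St,\Q_p)\cong\cG$.
\end{lem}

{\sc Proof:} Proposition \ref{matrix} below does not use this lemma. It shows that $\cL_\mu$ is not always zero, so ${\mathfrak n}\ne0$ by Proposition \ref{comp}.

We may check that ${\mathfrak n}_*$ is bijective over ${\mathbb C}$. The space $C^\infty(\Gamma\backslash G)$ is a direct sum of irreducible unitary representations $\pi$. By Shapiro's lemma it suffices to show that ${\mathfrak n}$ induces isomorphisms $\Hom_G(\St,\pi)\to\Ext^{m-1}_G(S_m,\pi)$.

Both groups vanish unless $\pi$ has the cuspidal support of the trivial representation. The only unitary representations with this support are the trivial and the Steinberg representation, by Casselman's theorem (see \cite{bw} Chapter XI). For these two the claim follows from (F2).\hfill$\Box$

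\section{The Abel--Jacobi class}
\label{abel}

A $C$-point of $X$ is an injective $K$-linear map $V\to C$, up to scalars. Let $Y^+\subset X_L$ be the subspace of $L$-linear maps, and $Y^-$ that of conjugate linear maps. Each is a Drinfel'd space of dimension $m-1$ over $L$. So (F4) gives
$$H^{m-1}(Y^\pm_C,\Z_p(m-1))=\St_L^*.$$
By Lemma \ref{res}, both restriction maps from $H^{m-1}(X_C,\Z_p(m-1))$ are dual to the inclusion $\St_L\subset S_{m-1}$. In particular they are equal.

Let $Z^\pm$ be the push forward of $\Gamma_H\backslash Y^\pm$ to $X_{\Gamma,L}$. These cycles are algebraic by GAGA. They are conjugate over $K$, hence have the same degree. By (F3), the cycle $Z=Z^+-Z^-$ is homologically trivial with rational coefficients.

Put $\cV=H^{2m-1}(X_{\Gamma,C},\Q_p(m))$. By Poincar\'e duality we view $AJ(Z)$ as an extension of $G_L$-modules
\begin{gather}0\longrightarrow\Q_p(1)\longrightarrow{\mathcal E}\longrightarrow\cV\longrightarrow0.\label{ajext}\end{gather}
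Explicitly, ${\mathcal E}$ is the cohomology in degree $2m-1$ of the fibre of the map
$$R\Gamma(X_{\Gamma,C},\Q_p(m))\longrightarrow\Q_p(1)[2-2m]$$
which is the trace along $Z^+$ minus the trace along $Z^-$. This is the dual of the description in \cite{jan} Lemma 9.4.

The rows of the covering spectral sequence have different Tate twists, so it degenerates over $\Q_p$. Let $F_\Gamma^\bullet$ be the resulting filtration of $\cV$. Then
$$F_\Gamma^r/F_\Gamma^{r+1}=H^r(\Gamma,S^*_{d-r})_\Q(r-m+1),\qquad\mbox{in particular}\quad F_\Gamma^{m-1}/F_\Gamma^m=\cG.$$
Kummer theory and pullback give a map
$$\iota:\Hom(\cG,\widehat{L^1}_\Q)\subset\Ext^1_{G_L}(\cG,\Q_p(1))\longrightarrow\Ext^1_{G_L}(F^{m-1}_\Gamma,\Q_p(1)).$$

\begin{lem}\label{inj} The map $\iota$ is injective.
\end{lem}

{\sc Proof:} The kernel of the pullback is the image of
$$\Hom_{G_L}(F^m_\Gamma,\Q_p(1))=\Hom(F_\Gamma^m/F_\Gamma^{m+1},\Q_p(1)).$$
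The conjugation of $L/K$ acts trivially on this group, and by $-1$ on $\Hom(\cG,\widehat{L^1}_\Q)$.\hfill$\Box$

\begin{satz}\label{main} The restriction of $AJ(Z)$ to $F_\Gamma^{m-1}$ is equal to $\iota(aj(Z))$ for a unique $aj(Z)\in\Hom(\cG,\widehat{L^1}_\Q)$. For all $\mu\in\Hom_\Gamma(\St,\Z_p)$ we have, in additive notation,
$$aj(Z)(\xi_\mu)=\pm e^{1-m}\cdot\cL'_\mu.$$
In particular, if $\cL'_\mu$ has infinite order for some $\mu$, then $AJ(Z)\ne0$.
\end{satz}

By Lemma \ref{iso} the formula determines $aj(Z)$. We first identify the traces, and then compute an extension class on the symmetric space.

\begin{lem}\label{trace} The traces of $\Gamma_H\backslash Y^+$ and $\Gamma_H\backslash Y^-$ define the same linear form on $H^{m-1}(\Gamma_H,\St_L^*)$. Up to sign it is evaluation at $z$.
\end{lem}

{\sc Proof:} This group is the top cohomology group of both varieties. An automorphism of $C$ inducing the conjugation of $L/K$ exchanges the two. It preserves symbols and traces, which proves the first claim.

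Every cochain of degree $m-1$ on $\cB_L$ is a cocycle, and $\delta_c$ takes the value $1$. So evaluation at $z$ is surjective. Hence the trace is $u_p$ times this evaluation, with $u_p\in\Z_p^\times$. In the same way we get $u_\ell\in\Z_\ell^\times$ for every prime $\ell$.

The line bundle ${\mathcal O}(1)$ descends to $\Gamma_H\backslash Y^+$. It has non-zero degree there, since ${\mathcal O}(-m)$ is the canonical bundle, which is ample. On $Y^+$ it is trivialized by any non-zero $x\in V$. So the $(m-1)$-th power of its Chern class is represented by the cocycle $(\gamma_i)_i\mapsto\pm\{(\gamma_ix)_i\}$. Its value at $z$ is an integer independent of $\ell$. Thus all the $u_\ell$ are one rational number, and this number is $\pm1$.\hfill$\Box$\\

Put $\cK=R\Gamma(X_C,\Z_p(m))$ and $M=\St_L^*(1)$. We work in the derived category of modules over the abstract group $\Gamma_H\times G_L$. Restriction to $Y^\pm$, followed by projection onto the top cohomology, gives maps $t^\pm:\cK\to M[1-m]$.

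Their difference $t$ is zero on $H^{m-1}(\cK)$. So the restriction of $t$ to $\tau_{\le m}\cK$ factors uniquely as
\begin{gather}\tau_{\le m}\cK\longrightarrow S_m^*[-m]\longrightarrow M[1-m].\label{fact}\end{gather}
The second arrow is the class of an extension
$$0\longrightarrow M\longrightarrow E\longrightarrow S_m^*\longrightarrow0.$$

Let $\sigma\in G_L$ fix all $p$-power roots of unity. Then $\sigma-1$ induces a map $S_m^*\to M$. Let $\kappa_\sigma:L^\times\to\Z_p(1)$ be the Kummer homomorphism attached to $\sigma$. Modulo each $p^r$ it is locally constant, so (\ref{theta}) defines a transpose $\Theta^*_{\kappa_\sigma}:S_m^*\to M$.

\begin{pro}\label{local} On $E$ we have $\sigma-1=\pm\Theta_{\kappa_\sigma}^*$.
\end{pro}

{\sc Proof:} We check this with coefficients in $\Lambda=\Z/p^r$. Let $L'$ be obtained from $L$ by adjoining the $2p^r$-th roots of unity. It is fixed by $\sigma$. Over $L'$ we have $\{-1\}=0$, hence $\{u\}\cup\{u\}=0$ for all units $u$. We identify $P(V)$ with a compact set of representatives in $V$.

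{\it Step 1.} Let $\xi\in\Hom(S_m,\Lambda)$ be given by a measure $\rho$. Exhaust $X$ by an increasing sequence of affinoids $U$. The classes $\int\{\x\}\,d\rho\in H^m(U_{L'},\Lambda(m))$ are compatible. So they come from a class $\widetilde\xi\in H^m(X_{L'},\Lambda(m))$. By Lemma \ref{res}, its image in $H^m(X_C,\Lambda(m))$ is $\xi$.

Let $\Z$ act through $\sigma$. Then $\widetilde\xi$ defines a class in $H^m(\Z,\cK\otimes^{\bf L}\Lambda)$. Let
$$h^\pm\in H^1(\Z,M/p^r)=M/p^r$$
be its images under $t^\pm$. The class comes from $\tau_{\le m}$. By (\ref{fact}), $h^+-h^-$ is therefore the image of $\xi$ under the connecting map of $E/p^r$. That is,
$$h^+-h^-=\pm(\sigma-1)\xi.$$

{\it Step 2.} Let $\x=(x_0,\ldots,x_m)$. Choose an $L$-linear relation $\sum_{i\in B}a_ix_i=0$, where $B$ is non-empty and all $a_i\ne0$. Put $a_i=1$ for $i\notin B$.

On $Y^+_{L'}$ the symbol of the tuple $(a_ix_i)_i$ vanishes. Indeed, it is divisible by a product $\{u_1\}\cup\ldots\cup\{u_k\}$ with $u_1+\ldots+u_k=1$. Such a product is zero, by the usual induction from the Steinberg relation (\cite{mil} Lemma 1.3). The induction is valid on $Y^+$, because each partial sum is either zero or a unit.

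Expand this symbol multilinearly. Modulo terms containing the Kummer classes of two constants, we find
\begin{gather}\{\x\}|_{Y^+}\equiv\sum_{i\in B}(-1)^i\,\{a_i\}\cup\{\x^i\}.\label{expand}\end{gather}
On $Y^-$ the same formula holds with $\overline a_i$ in place of $a_i$.

{\it Step 3.} Let $f\in\St_L$, and let $U^+=U_L\cap Y^+$ for a large $U$. The classes in $H^m(U^+_{L'},\Lambda(m))$ which vanish over $C$ map to $H^1(\Z,H^{m-1}(U^+_C,\Lambda(m)))$. Follow this map by the form ${\rm res}_f$ of Lemma \ref{res}, applied to $Y^+$. The composite sends the restriction of $\widetilde\xi$ to $h^+(f)$. It sends $\{a\}\cup\{\x^i\}$ to $\kappa_\sigma(a)f(\x^i)$. It kills terms with two constants, since $H^2(\Z,\Lambda)=0$.

If $\x$ does not span $V$ over $L$, then all $f(\x^i)$ are zero. If it does, Cramer's rule allows us to take $B=\{i:\Delta(\x^i)\ne0\}$ and $a_i=(-1)^i\Delta(\x^i)$. In both cases (\ref{expand}) yields
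$$h^+(f)=\int\sum_i(-1)^i\kappa_\sigma(\Delta(\x^i))\,f(\x^i)\,d\rho(\x),$$
where terms with $f(\x^i)=0$ are omitted. For $h^-(f)$ we replace $\Delta$ by $\overline\Delta$. Subtracting gives $(h^+-h^-)(f)=\xi(\Theta_{\kappa_\sigma}f)$.\hfill$\Box$\\

{\sc Proof of Theorem \ref{main}:} The trace identifies $H^{m-1}(\Gamma_H,M)$ with $\Z_p(1)$. We obtain an exact sequence
$$0\longrightarrow\Z_p(1)\longrightarrow H^{m-1}(\Gamma_H,E)\longrightarrow H^{m-1}(\Gamma_H,S_m^*)\longrightarrow0.$$
It is exact on the right since $\Gamma_H$ has cohomological dimension $m-1$. It is exact on the left since $\Z_p(1)$ has no Galois invariants. Tensor with $\Q$ and pull back to $\cG$. This gives an extension ${\mathcal E}_0$ of $\cG$ by $\Q_p(1)$.

By Lemma \ref{trace}, the map which defines (\ref{ajext}) is the composite
$$R\Gamma(\Gamma,\cK)\longrightarrow R\Gamma(\Gamma_H,\cK)\stackrel{t}{\longrightarrow}R\Gamma(\Gamma_H,M)[1-m]\longrightarrow\Z_p(1)[2-2m].$$
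Moreover $F_\Gamma^{m-1}=H^{2m-1}(\Gamma,\tau_{\le m}\cK)_\Q$. So (\ref{fact}) shows that the restriction of ${\mathcal E}$ to $F^{m-1}_\Gamma$ is, up to sign, the pullback of ${\mathcal E}_0$. In particular ${\mathcal E}_0$ is a continuous representation.

By Kummer theory the class of ${\mathcal E}_0$ is a linear map $a:\cG\to\widehat{L^\times}_\Q$. For $\sigma$ as above, Proposition \ref{local}, Lemma \ref{trace} and Proposition \ref{comp} give
$$\kappa_\sigma(a(\xi_\mu))=\pm\xi_\mu(\Theta_{\kappa_\sigma}z)=\pm e^{1-m}\cL_\mu(\kappa_\sigma)=\pm e^{1-m}\kappa_\sigma(\cL'_\mu).$$
Restriction to the $p$-cyclotomic extension is injective on $H^1(L,\Q_p(1))$. So the $\kappa_\sigma$ separate the points of $\widehat{L^\times}_\Q$, and $a(\xi_\mu)=\pm e^{1-m}\cL'_\mu$. By Lemma \ref{iso}, the map $a$ takes values in $\widehat{L^1}_\Q$. Uniqueness is Lemma \ref{inj}.\hfill$\Box$

\section{Periodic apartments and Griffiths groups}
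\label{nonv}

For a basis $\x$ of $V$, let $D_\x\subset{\rm GL}(V)$ be its diagonal torus, and put $\Gamma_\x=\Gamma\cap D_\x$. Call $\x$ {\it periodic} if $\Gamma_\x$ is cocompact in $G\cap D_\x$. Call $\x$ {\it generic} if\\
--- all entries of the matrix of $\alpha$ in the basis $\x$ are non-zero,\\
--- every $\x_I$ with $|I|=m$ is an $L$-basis, and\\
--- the elements $\nu(\x_I)$ are pairwise distinct.\\
The generic bases form a non-empty Zariski open set.

\begin{lem}\label{orb} Let $\x$ be generic. For $v\in\St$ the integrand of
$$J(\x,v)=\int_Hv(h^{-1}\x)\,dh$$
has compact support. There are integers $n_I(\x)$ such that
$$J(\x,v_\varphi)=\sum_In_I(\x)\,\varphi(\nu(\x_I)),\qquad\sum_In_I(\x)=0.$$
The functions $n_I$ are $\widetilde H$-invariant, locally constant, and not identically zero.
\end{lem}

{\sc Proof:} The function $v$ has compact support in ${\rm GL}(V)/D_\x$. So $v(h^{-1}\x)\ne0$ implies $t=h\omega$ for some $t\in D_\x$ and some $\omega$ in a fixed compact set. Then $t^{-1}\alpha t=\omega^{-1}\alpha\omega$ is bounded. As no entry of $\alpha$ is zero, $t$ is bounded modulo scalars. Hence $h$ is bounded. The bound is uniform near $\x$, so $J(\x,v)$ is locally constant in $\x$.

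We have $J(\x,v_\varphi)=\sum_cv_{c,\varphi}(\x)$. Let $\x'_I$ be the basis of $W_I\cong V/W_I$ defined by $\x_{I^c}$. The formula for ${\rm sh}$ gives the stated expression, with
$$n_I(\x)=\epsilon_I\sum_c\delta_c(\x_I)\,\delta_c(\x'_I).$$
Take for $\varphi$ the characteristic function of a small neighbourhood of $\nu(\x_I)$. This shows that the sum is finite and that $n_I$ is locally constant. Its $\widetilde H$-invariance is clear. Corollary \ref{zero} gives $\sum_In_I(\x)=J(\x,v_1)=0$.

The intersection of two apartments is convex, so the non-zero terms of $n_I(\x)$ have the same sign. Thus $n_I(\x)\ne0$ as soon as the apartments of $\x_I$ and $\x'_I$ share a chamber. This holds for all bases near one with $\x_{I^c}=\alpha\x_I$.\hfill$\Box$

\begin{lem}\label{frame} There are a generic periodic basis $\x$ and a continuous homomorphism $\lambda:L^1\to\Z_p$ such that $b=\sum_In_I(\x)\lambda(\nu(\x_I))$ is non-zero.
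\end{lem}

{\sc Proof:} Choose an open set of generic bases on which the $n_I$ are constant and not all zero. Over $L$, the polynomials $\Delta(\x_I)$ and $\overline{\Delta(\x_I)}$ are the maximal minors of two independent $m\times2m$ matrices. They are irreducible and pairwise non-proportional. So the rational function $\prod_I\nu(\x_I)^{n_I}$ is not constant. On a smaller open set its values avoid the finitely many roots of unity in $L$. Each such value is detected by some $\lambda$.

It remains to recall why periodic bases are dense. Let $\x$ be any basis. Choose $a\in G\cap D_\x$ whose eigenvalues have distinct valuations, and a small principal congruence subgroup $U\subset G$ with respect to $\x$. Since $\Gamma\backslash G$ has finite volume, $\Gamma$ contains an element $\gamma\in Ua^kU$ for some $k\ge1$. By successive approximation, $\gamma$ is $U$-conjugate to an element of $a^k(U\cap D_\x)$. So $\gamma$ is regular, and diagonal in a basis close to $\x$. As $\Gamma$ is cocompact, the centralizer of $\gamma$ in $\Gamma$ is cocompact in its centralizer in $G$. Hence this basis is periodic.\hfill$\Box$\\

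The next proof removes unwanted double cosets by congruence conditions, in the manner of Millson and Raghunathan \cite{mr}. Infinitely many double cosets may contribute to $\cL'_\mu$, but only finitely many contribute modulo a given power of $p$.

\begin{pro}\label{matrix} For every $r\ge1$ there are a normal subgroup $\Gamma'\subset\Gamma$ of finite index, an element $\mu\in\Hom_{\Gamma'}(\St,\Z)$ and elements $g_1,\ldots,g_r\in\Gamma$ such that
$$\det\bigl(\cL_{g_i^{-1}g_j\mu}(\lambda)\bigr)_{i,j}\ne0.$$
Here the measures are formed with respect to $\Gamma'$.
\end{pro}

{\sc Proof:} Let $\x,\lambda,b$ be as in Lemma \ref{frame}. For a normal subgroup $\Gamma'$ of finite index, put
$$\mu(v)=\sum_{\gamma\in\Gamma'/\Gamma'_\x}v(\gamma\x).$$
The sum is finite because $\x$ is periodic. By (\ref{period}), for $g\in\Gamma$ we have
\begin{gather}\cL_{g\mu}(\varphi)=\int_{\Gamma'_H\backslash H}\ \sum_{\gamma\in g\Gamma'/\Gamma'_\x}v_\varphi(h^{-1}\gamma\x)\,dh.\label{unfold}\end{gather}
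We split this according to the double cosets $\Gamma'_H\gamma\Gamma'_\x$.

For $k\ge1$ let $\varphi:L^1\to\Z$ be locally constant with $\varphi\equiv\lambda$ modulo $p^k$. Let $\Sigma$ be the set of $\gamma\in\Gamma$ such that $v_\varphi(h^{-1}\gamma\x)\ne0$ for some $h\in H$. By cocompactness of $\Gamma_H$ and periodicity of $\x$, it is a finite union of double cosets $\Gamma_H\gamma\Gamma_\x$.

{\it The main terms.} Put $\Sigma_0=\Gamma\cap\widetilde HD_\x$, and let $\gamma=ht\in\Sigma_0$. An element of $D_\x$ which commutes with $\alpha$ is a scalar. As $\Gamma$ is torsionfree, $\Gamma_H\cap\gamma\Gamma_\x\gamma^{-1}$ is therefore trivial. By Lemma \ref{orb}, the double coset of $\gamma$ contributes
$$J(h\x,v_\varphi)=\sum_In_I(\x)\,\varphi\bigl(\nu(h)\nu(\x_I)\bigr)\equiv b\pmod{p^k}$$
to (\ref{unfold}). Here we used $\sum_In_I(\x)=0$.

For large $k$ this shows $\Sigma_0\subset\Sigma$. So $\Sigma_0$ consists of finitely many double cosets $\Gamma_H\gamma\Gamma_\x$, say $N$, and $N$ does not depend on $k$. Now fix $k$ such that $p^k$ divides none of $b,2b,\ldots,nNb$. Fix $\varphi$, and hence $\Sigma$, accordingly.

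{\it The other terms.} For $\gamma\in G$, let $(y_{ij})$ be the matrix of $\gamma^{-1}\alpha\gamma$ in the basis $\x$. Let $\beta(\gamma)$ be the tuple of all
$$y_{ii},\qquad y_{ij}y_{ji},\qquad y_{ij}y_{jl}y_{li}.$$
This is a non-constant polynomial map. It is constant on the intersection of $G$ with each double coset $\widetilde H\gamma D_\x$, so $\beta(\Sigma)$ is finite.

Suppose $\beta(\gamma)=\beta(1)$. Put $t_j=y_{1j}/\alpha_{1j}$. Then $y_{ij}=\alpha_{ij}t_j/t_i$ for all $i,j$. So $\gamma^{-1}\alpha\gamma=t^{-1}\alpha t$ with $t\in D_\x$, that is, $\gamma\in\widetilde HD_\x$.

The lattice $\Gamma$ is Zariski dense in $G$. So we can choose $g_1,\ldots,g_r\in\Gamma$ with $\beta(g_i^{-1}g_j)\notin\beta(\Sigma)$ for $i\ne j$. Let $R\subset K$ be a finitely generated ring containing\\
--- the matrix entries of all elements of $\Gamma$,\\
--- the $\alpha_{ij}$ and their inverses, and\\
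--- the inverses of all non-zero differences between coordinates of the tuples in $\beta(\Sigma)$ and the tuples $\beta(g_i^{-1}g_j)$.\\
Let ${\mathfrak m}$ be a maximal ideal of $R$. Let $\Gamma'$ be the kernel of the reduction map from $\Gamma$ to the finite group ${\rm SL}_n(R/{\mathfrak m})$. Comparing values of $\beta$ modulo ${\mathfrak m}$ shows
$$\Gamma'\cap\Sigma=\Gamma'\cap\Sigma_0,\qquad g_i^{-1}g_j\Gamma'\cap\Sigma=\emptyset\quad(i\ne j).$$

{\it Counting.} Let $\gamma\in\Gamma'\cap\Sigma_0$. Suppose $h\gamma t\in\Gamma'$ with $h\in\Gamma_H$ and $t\in\Gamma_\x$. Modulo ${\mathfrak m}$ we then have $h=t^{-1}$. This matrix is diagonal and commutes with $\alpha$, so it is a scalar $n$-th root of unity. It determines the double coset $\Gamma'_Hh\gamma t\Gamma'_\x$.

Hence $\Gamma'\cap\Sigma_0$ consists of $N'$ double cosets of $\Gamma'_H$ and $\Gamma'_\x$, with $1\le N'\le nN$. By (\ref{unfold}), our matrix is congruent modulo $p^k$ to $N'b$ times the identity matrix. Since $p^k$ does not divide $N'b$, its determinant is non-zero.\hfill$\Box$\\

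Let $A\subset CH^m(X_{\Gamma',\overline K})_\Q$ be spanned by the images, under algebraic correspondences, of homologically trivial cycles of codimension $<m$ on smooth projective varieties. For $m\ge2$ it contains all algebraically trivial cycles, since these come from divisors of degree zero on curves.

\begin{satz}\label{griff} Let $m\ge2$, and let $\Gamma\subset{\rm SL}_{2m}(K)$ be any discrete, cocompact and torsionfree subgroup. For every $r$ there are a normal subgroup $\Gamma'\subset\Gamma$ of finite index and $r$ homologically trivial cycles of codimension $m$ on $X_{\Gamma',\overline K}$ which are linearly independent modulo $A$. In particular, the Griffiths group of $X_{\Gamma',\overline K}$ in codimension $m$ has rank at least $r$.
\end{satz}

{\sc Proof:} Choose $L$, and an $L$-structure on $V$ as in Proposition \ref{exist}. Take $\Gamma',\mu,g_i$ from Proposition \ref{matrix}, and form $Z$ on $X_{\Gamma'}$. The group $\Gamma/\Gamma'$ acts on $X_{\Gamma'}$ over $K$. By Theorem \ref{main},
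$$\lambda\bigl(aj(g_iZ)(\xi_{g_j\mu})\bigr)=\pm e^{1-m}\cL_{g_i^{-1}g_j\mu}(\lambda).$$
By Lemma \ref{inj}, the classes $AJ(g_iZ)$ are linearly independent. They stay so over any finite extension $L'$ of $L$.

It remains to show that $AJ$ vanishes on $A$. The map $AJ$ is compatible with correspondences. So it suffices to show that every $G_{L'}$-equivariant map
$$H^{2j-1}(T_C,\Q_p(j-m))\longrightarrow H^d(X_{\Gamma',C},\Q_p)$$
is zero, for $T$ smooth and projective and $j<m$. For this we may enlarge $L'$ and shrink $\Gamma'$. Thus we may assume that both representations are semistable, and that $X_{\Gamma'}$ has strictly semistable reduction.

We pass to $(\phi,N)$-modules by Tsuji's theorem \cite{tsu}. On the target, $N^d$ identifies the two extreme graded pieces of the covering filtration. This is the monodromy weight theorem of de Shalit \cite{desh} and Ito \cite{ito}; see \cite{gk} section 3. All $d+1$ graded pieces have the same dimension by (F3). So all Jordan blocks of $N$ have size $d+1$, and the kernel of $N$ is the part of slope $0$.

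A non-zero $(\phi,N)$-submodule meets this kernel, hence has $0$ among its slopes. But all slopes of the source are at least $m-j>0$. So the image is zero.\hfill$\Box$\\

{\it Remark:} Algebraic equivalence is not affected by extensions of algebraically closed fields. So the assertion on Griffiths groups holds for the complex varieties obtained from any embedding $\overline K\to{\mathbb C}$.

\section{Appendix: Periods}
\label{peri}

The group $\widetilde H$ acts on $C^\infty(L^1,\Q)$ through $\nu$. The following result shows that the vectors $v_\varphi$ in (\ref{period}) are test vectors for all the periods in question. It is close to Chommaux's analysis of invariant linear forms on the Steinberg representation \cite{cho}.

\begin{satz} The map $\varphi\mapsto v_\varphi$ induces an $\widetilde H$-equivariant surjection
$$C^\infty(L^1,\Q)/\Q\longrightarrow H_0(H,\St_\Q).$$
Hence, for a character $\chi$ of $L^1$ of finite order, $\cL_\mu(\chi)\ne0$ if and only if the period ${\mathcal P}_\mu$ is non-zero on the eigenspace of $H_0(H,\St_{\overline\Q})$ corresponding to $\chi$.
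\end{satz}

{\sc Proof:} For $h\in\widetilde H$ we have $hv_{c,\varphi}=v_{hc,h\varphi}$, and $H$ is transitive on chambers. This gives the equivariance. Constants are killed by Corollary \ref{zero}. Let ${\mathcal I}_O\subset{\mathcal I}$ consist of the sections with compact support in $O$. We prove surjectivity in two steps.

First we show that ${\mathcal I}_O$ surjects onto $H_0(H,\St_\Q)$. Every full $K$-flag $F_\bullet$ in $V$ is split by a decomposition of $V$ into $L$-lines. To see this, let $j$ be minimal with $LF_1\subset F_j$. Choose a $K$-linear form which vanishes on $F_{j-1}$ but not on $LF_1$, and let $V'$ be the largest $L$-subspace of its kernel. Then $V=LF_1\oplus V'$ splits the flag, and we conclude by induction.

It follows that $\widetilde H$ has finitely many orbits on the flag variety. The stabilizer $Q$ of $F_\bullet$ contains the diagonal torus $(K^\times)^m$. It is contained in the Borel subgroup fixing the $L$-flag $LF_\bullet$.

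If the Lie algebra of $Q$ is diagonal, it is $K^m$. The orbit then has dimension $2m^2-m$, so it is open and lies over $O$. Otherwise a regular dominant element of $(K^\times)^m\cap H$ does not preserve the Haar measure of $Q\cap H$. Then no $H$-orbit in $\widetilde H/Q$ carries an invariant distribution. These $H$-orbits are the fibres of $\widetilde H/Q\to\widetilde H/HQ$, so $C_c^\infty(\widetilde H/Q,\Q)$ has no $H$-coinvariants. Filtering the functions on the flag variety by orbits proves the first claim.

Next, $H_0(H,{\mathcal I}_{O,\Q})$ is a module over $C^\infty(L^1,\Q)$. Its fibre at $t=\nu(W)$ is
$$H_0({\rm SL}(W),\St(W)\otimes\St(W))_\Q.$$
This has dimension one, and is detected by the positive definite invariant form $\langle\ ,\ \rangle$ on $\St(W)$. The image of $s_c$ in it is
$$\int_{\nu(W)=t}\langle\delta_c|_W,\delta_c|_W\rangle\,dW.$$
Since $H$ is transitive on chambers, some $\cB_W$ with $\nu(W)=t$ contains $c$. So the integral is positive. Thus $s_c$ generates every fibre, and hence the whole module.\hfill$\Box$

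\section{Appendix: Existence of the cycles}
\label{exis}

\begin{pro}\label{exist} Let $m\ge2$. For every $\Gamma$ and every quadratic extension $L/K$, there is an $L$-structure on $V$ such that $\Gamma_H$ is cocompact in $H$.
\end{pro}

{\sc Proof:} By Margulis' arithmeticity theorem \cite{mar}, $\Gamma$ is commensurable with a $\{v\}$-arithmetic subgroup of a group ${\bf G}={\rm SU}(B,*)$ over a totally real field $F$. Here $B$ is central simple of degree $2m$ over a totally imaginary quadratic extension $F'=F(\sqrt D)$, and $*$ is a positive involution of the second kind. The place $v$ satisfies $F_v\cong K$ and ${\bf G}(F_v)\cong G$.

For $a\in F^\times$ consider the $F$-variety
$$Q_a=\{y\in B:\ y^*=y,\ y^2=a,\ {\rm Trd}(y)=0\}.$$
It is a homogeneous space under the simply connected group ${\bf G}$. Its geometric stabilizer ${\rm S}({\rm GL}_m\times{\rm GL}_m)$ is connected, and its maximal toric quotient has dimension one. Such spaces satisfy the Hasse principle, by Borovoi \cite{bor} section 7.

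We now look for local points. At a place $w$ where ${\bf G}$ is quasi-split, we have $B_w=M_m(F_w)\otimes M_2(F_w)\otimes F'_w$. The involution is the product of transposition, the symplectic involution and conjugation. For any $a$ we get the point $1\otimes y_0\otimes\sqrt D$, where $y_0$ has trace zero and square $a/D$.

At each of the finitely many other places we can find points for one square class of $a$. If $w$ does not split in $F'$, then $*$ comes from a hermitian form, and we take ${\rm diag}(1^m,(-1)^m)$ in an orthogonal basis. This includes the real places. If $w$ splits, we use that a central simple algebra of even degree over $F_w$ contains a quadratic field.

By weak approximation, choose $a$ in these square classes and with $F_v(\sqrt a)\cong L$. Then $Q_a$ has an $F$-point $y$, and $y$ defines an $L$-structure on $V$. The derived group ${\bf H}$ of the centralizer of $y$ in ${\bf G}$ satisfies ${\bf H}(F_v)=H$. It is compact at all infinite places, so its $\{v\}$-arithmetic subgroups are cocompact in $H$.\hfill$\Box$

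\end{document}
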